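\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumptions}[thm]{Assumptions}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\sH}{\mathcal H}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sO}{\mathcal O}
\newcommand{\sK}{\mathscr K}
\newcommand{\sC}{\mathscr C}
\newcommand{\sF}{\mathscr F}
\newcommand{\sS}{\mathscr S}
\newcommand{\sfL}{\mathsf L}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\triv}{\mathrm{triv}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Ind}{Ind}
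\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\KZ}{KZ}
\DeclareMathOperator{\add}{add}

\begin{document}
\title[Stratifying by the Kazhdan--Lusztig order]{Stratifying Hecke endomorphism algebras by the Kazhdan--Lusztig order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sum of the $q$-permutation modules of a generic Hecke algebra is enlarged to a module whose endomorphism algebra is stratified by the Kazhdan--Lusztig order on two-sided cells, with no refinement by a height function. This proves the Du--Parshall--Scott conjecture in its original form. Whenever Lusztig's properties P1--P15 hold, the enlargement is canonical, and all its complex specializations give categories $\sO$ of rational Cherednik algebras. The tool for this is an $\Ext^1$-vanishing theorem for left cell modules over $\mathbb Z[t,t^{-1}]$.
\end{abstract}
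\maketitle

\section{Introduction}

This paper concerns a conjecture of Du, Parshall and Scott \cite[Conj.~2.5.2]{DPS98}, which asks for an analog of the $q$-Schur algebra in every Lie type. Let $\sH$ be the generic Hecke algebra of a finite Coxeter system $(W,S)$ with weight function $L$. Let $\Omega$ be the set of left cells, and write $S(\omega)$ for a left cell module and $S_\omega$ for its dual. Let $T=\bigoplus_{J\subseteq S}x_J\sH$ be the sum of the $q$-permutation modules. When $\sH$ comes from a finite group of Lie type, the conjecture predicts a module $T^+=T\oplus X$, with $X$ filtered by dual left cell modules, such that the modules $\Hom_\sH(S_\omega,T^+)$ form a stratifying system for $A^+=\End_\sH(T^+)$. The preorder on $\Omega$ is to be the opposite $\leq_{LR}^\op$ of the Kazhdan--Lusztig preorder.

The conjecture was relaxed in \cite[Conj.~1.2]{DPS15} to allow any preorder whose classes are the two-sided cells. The main theorem of \cite{DPS17}, Theorem 4.9 there, gives a stratifying system for a preorder defined by a height function, but its module $T^\dagger$ is not shown to contain $T$. The strongest earlier result is in the monograph \cite{DPS22}. It makes $T$ a summand and proves the relaxed conjecture, again for a height preorder. Such a preorder compares any two cells of different heights, so it loses information. For example, the cell of $\mathfrak S_7$ labeled $(4,1,1,1)$ is incomparable with both $(3,3,1)$ and $(3,2,2)$, which are comparable. No height preorder can behave in this way.

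Our first result, Theorem \ref{first}, removes the height function. For every finite Coxeter group and every positive weight function, it constructs $T^+=T\oplus X$ with $A^+$ stratified by $\leq_{LR}^\op$ itself. The standard modules are indexed by $\Omega$ as soon as Lusztig's property P9 holds, and by a possibly larger set otherwise. Since P9 holds in all Lie types, the original conjecture follows. The proof is short and does not use \cite{DPS22}.

Our second result assumes Lusztig's properties P1--P15, which are known in all Lie types and for all equal parameter cases. The exact categories of \cite{DPS17,DPS22} are designed to exclude extensions in the wrong order. We prove that such extensions hardly exist. If $\theta$ is the least common multiple of the elements $1+t^{2L(s)}$, $s\in S$, then, over $\mathbb Z[t,t^{-1}]$,
$$\theta\cdot\Ext^1_\sH(S(\omega),S(\nu))=0\quad\text{unless }\nu<_{LR}\omega .$$
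Theorem \ref{vanishing} is a sharper form of this. It leads to the main result, Theorem \ref{main}. The Morita class of $A^+$ depends only on $(W,S,L)$, and the construction is compatible with parabolic induction and restriction. Moreover, for \emph{every} specialization of $t$ in $\mathbb C^\times$, the modules for the specialized algebra form a category $\sO$ of a rational Cherednik algebra. On the way, we show that this category $\sO$ is a highest weight category for the Kazhdan--Lusztig order (Theorem \ref{order}).

The closest earlier results of the second kind are \cite[Cor.~3.2, Thm.~6.5]{DPS15}. They treat equal parameters, after localization at a cyclotomic polynomial, exclude $t^2=-1$, and use a height preorder. Orders on $\sO$ coarser than the usual one were found in \cite{CGG12} for the groups $G(\ell,1,n)$, in terms of symbols, and in \cite{GGJL17} for all reflection groups, in terms of chains of parabolic subgroups.

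Several ideas are borrowed. The exact structure defined by parabolic fixed points comes from \cite{DPS22}. Iterated universal extensions go back to \cite{DR92} and are used in \cite[Thm.~4.7]{DPS17}; see also \cite{Dy} for exact categories stratified by posets. What is added in \S3 is a splitting condition which keeps incomparable cells apart. The method of \S5.2 follows \cite{GGOR03,Ro08}, with supports of codimension one handled as in \cite{Lo16,RSVV16}. Reaching $\leq_{LR}$ through induction and sign twists is an idea of \cite{Ge12}. One step, Proposition \ref{induced}, is proved type by type and uses published tables for the exceptional groups. Theorem \ref{first} does not depend on it.

\section{Stratified algebras and relative extensions}

In this section $\sK$ is a Noetherian domain with fraction field $K$. Algebras are finite and projective over $\sK$. Modules are finitely generated, and are left modules unless stated otherwise. We write $\add M$ for the class of summands of finite direct sums of copies of $M$.

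\subsection{Stratifying systems}
Let $A$ be a $\sK$-algebra and $(\Lambda,\preceq)$ a finite preordered set. Write $\lambda\prec\mu$ if $\lambda\preceq\mu$ but $\mu\not\preceq\lambda$. Following \cite[\S2.1]{DPS17}, a \emph{stratifying system} consists of $\sK$-projective $A$-modules $\Delta(\lambda)$ and projective $A$-modules $P(\lambda)$, $\lambda\in\Lambda$, with three properties.
\begin{itemize}
\item[(SS1)] If $\Hom_A(P(\lambda),\Delta(\mu))\neq0$, then $\lambda\preceq\mu$.
\item[(SS2)] Each simple $A$-module is a quotient of some $\Delta(\lambda)$.
\item[(SS3)] $P(\lambda)$ is filtered with top section $\Delta(\lambda)$ and remaining sections among the $\Delta(\mu)$, $\mu\succ\lambda$.
\end{itemize}
Such a system survives base change to any commutative Noetherian ring. It gives a standard stratification of $A$ with one stratum for each equivalence class in $\Lambda$ \cite[Thm.~1.2.8]{DPS98}.

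\subsection{An exact structure}
Let $H$ be a $\sK$-algebra, and let $Y$ be a $\sK$-projective $H$-module having $H$ as a summand. A short exact sequence $N\to X\to M$ of $H$-modules is a \emph{conflation} if $\Hom_H(Y,X)\to\Hom_H(Y,M)$ is onto. Its two maps are then an \emph{inflation} and a \emph{deflation}. Conflations define an exact structure on $H$-mod \cite[Lem.~3.1]{DPS17}. Their classes form an additive subfunctor
$$\Ext^1_Y(M,N)\subseteq\Ext^1_H(M,N),$$
whose values are finite $\sK$-modules. A conflation gives the usual six-term exact sequence in either variable \cite{AS93,DRSS99}.

Clearly $\Ext^1_Y(Y,-)=0$. Generators of $\Hom_H(Y,M)$ give a conflation $Z\to Y^a\to M$, and $\Ext^1_Y(M,N)$ is the cokernel of $\Hom_H(Y^a,N)\to\Hom_H(Z,N)$. Thus $\Ext^1_Y$ commutes with flat base change.

\section{A construction of stratifying systems over a given poset}

\begin{assumptions}\label{assume}
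Keep $H$ and $Y$ as in \S2.2. Assume that $\sK$ is regular of dimension at most $2$ and that $H_K$ is semisimple. Each simple $H_K$-module carries a label in a finite poset $(\sC,\leq)$. There is given a finite family of nonzero $\sK$-projective $H$-modules $S(\lambda)$, $\lambda\in\Lambda$, such that all simple constituents of $S(\lambda)_K$ have the same label $c(\lambda)$.
\end{assumptions}

List $\sC$ as $c_1,\dots,c_n$ so that $c_i<c_j$ implies $i<j$. Let $\sS_i$ be the class of finite direct sums of modules $S(\lambda)$ with $c(\lambda)=c_i$. Let $\sF$ be the class of modules having a finite filtration in which each inclusion is an inflation and each section is some $S(\lambda)$. The middle term of a conflation lies in $\sF$ if the outer terms do.

For a torsion-free module $M$ and $I\subseteq\sC$, let $M_I$ be the intersection of $M$ with the sum of the simple submodules of $M_K$ having labels in $I$. This is functorial in $M$. The quotient $M/M_I$ is torsion-free, and $(M/M_I)_{I'}=M_{I'}/M_I$ if $I\subseteq I'$. Put
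$$M_i=M_{\{c_1,\dots,c_i\}},\qquad M_{\not>c}=M_{\{d\,:\,d\not>c\}}.$$
Note that $M_i\subseteq M_{\not>c_i}$.

For $U\in\sS_i$, call a conflation $U\to X\to M$ \emph{admissible} if $X\to M$ has a section over the submodule $M_{\not>c_i}$. The admissible classes form the finite $\sK$-module
$$\Adm(M,U)=\ker\bigl(\Ext^1_Y(M,U)\to\Ext^1_Y(M_{\not>c_i},U)\bigr),$$
which is an additive functor of $M$ and of $U\in\sS_i$. Call $M$ \emph{flagged} if, for each $i$, the module $M_i/M_{i-1}$ lies in $\sS_i$ and
\begin{equation}\label{flag}
M_i/M_{i-1}\longrightarrow M/M_{i-1}\longrightarrow M/M_i
\end{equation}
is an admissible conflation.

\begin{lem}\label{lift}
Let $M$ be flagged. Let $Z$ be torsion-free, with $\Adm(Z,U)=0$ for all $j$ and all $U\in\sS_j$. Then each map
$$\Hom_H(Z,M_i)\to\Hom_H(Z,M_i/M_{i-1})$$
is onto. In particular, every $M_i$ lies in $\sF$.
\end{lem}

\begin{proof}
The pullback of \eqref{flag} along a map $Z\to M/M_i$ is admissible, hence split. So the map lifts to $M/M_{i-1}$. By repetition, a map $Z\to M_i/M_{i-1}\subseteq M/M_{i-1}$ lifts to $M$, and the lift has image in $M_i$. For the last assertion, take $Z=Y$.
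\end{proof}

\begin{construction}\label{construct}
Let $c(\lambda)=c_k$, and put $Q^k=S(\lambda)$. Suppose that $1\leq i<k$ and that $Q^{i+1}$ is defined. Put $U_i=\bigoplus_{c(\mu)=c_i}S(\mu)$. Choose generators $\epsilon_1,\dots,\epsilon_a$ of $\Adm(Q^{i+1},U_i)$, with $a=0$ if this module is zero. Let
$$U_i^{a}\longrightarrow Q^i\longrightarrow Q^{i+1}$$
be the admissible conflation with class $(\epsilon_1,\dots,\epsilon_a)$. A conflation splits when pulled back along its own deflation. Therefore
\begin{equation}\label{universal}
\Adm(Q^{i+1},U_i)\to\Adm(Q^i,U_i)\quad\text{is zero.}
\end{equation}
Finally, put $Y(\lambda)=Q^1$.
\end{construction}

\begin{lem}\label{young}
Let $c(\lambda)=c_k$ and $M=Y(\lambda)$.

(a) $M$ is flagged and $M/M_{k-1}=S(\lambda)$. For $i\neq k$, the section $M_i/M_{i-1}$ is zero unless $c_i<c_k$.

(b) $\Adm(M,U)=0$ for all $i$ and all $U\in\sS_i$.
\end{lem}

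\begin{proof}
The kernel of $M\to Q^{i+1}$ is $M_i$, so $M$ is flagged by construction. Suppose inductively that all labels in $Q^{i+1}$ are $\leq c_k$. If $c_i\not<c_k$, none of them is $>c_i$. Then $Q^{i+1}_{\not>c_i}=Q^{i+1}$, so $\Adm(Q^{i+1},U_i)=0$ and $Q^i=Q^{i+1}$. This proves (a).

In (b) we may take $U=U_i$. If $i\geq k$, then $M_{\not>c_i}=M$ and there is nothing to prove. Let $i<k$, and let $U\to X\to M$ be admissible, with section $\sigma$ over $M_{\not>c_i}$. It is the pullback of the short exact sequence
$$U\longrightarrow X/\sigma(M_i)\longrightarrow M/M_i=Q^{i+1}.$$
This sequence is a conflation, because the composite $X\to M\to M/M_i$ is a deflation. It is admissible, because $\sigma$ induces a section over $M_{\not>c_i}/M_i$. Since $M\to Q^{i+1}$ factors through $Q^i$, its pullback to $M$ splits by \eqref{universal}.
\end{proof}

\begin{thm}\label{abstract}
Keep Assumptions \ref{assume}, and suppose that $Y$ is flagged. Put
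$$Y^+=Y\oplus\bigoplus_{\lambda\in\Lambda}Y(\lambda),\qquad A^+=\End_H(Y^+)^\op .$$
Then $\Delta^+(\lambda)=\Hom_H(Y^+,S(\lambda))$ and $P^+(\lambda)=\Hom_H(Y^+,Y(\lambda))$ form a stratifying system for $A^+$, where $\lambda\preceq\mu$ means $c(\lambda)\geq c(\mu)$.
\end{thm}

\begin{proof}
Each of $A^+$ and $\Delta^+(\lambda)$ is the kernel of a map between finite projective $\sK$-modules. It is $\sK$-projective, as $\sK$ has global dimension at most $2$. The module $P^+(\lambda)$ is a summand of $A^+$, and
$$\Hom_{A^+}(P^+(\lambda),\Delta^+(\mu))=\Hom_H(Y(\lambda),S(\mu)).$$
If this is nonzero, the label $c(\mu)$ occurs in $Y(\lambda)_K$. So (SS1) follows from Lemma \ref{young}(a).

By Lemma \ref{young}(b), we may take $Z=Y^+$ in Lemma \ref{lift}. Thus, for flagged $M$, the module $\Hom_H(Y^+,M)$ is filtered with sections $\Hom_H(Y^+,M_i/M_{i-1})$. The case $M=Y(\lambda)$ is (SS3). The case $M=Y^+$ shows that $A^+$ is filtered by modules $\Delta^+(\lambda)$. Given a simple quotient of $A^+$, the first term of this filtration with nonzero image provides a section mapping onto it. This is (SS2).
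\end{proof}

\section{Cell modules and construction of $T^+$}

Let $(W,S)$ be a finite Coxeter system with a weight function $L$ taking positive integer values on $S$. Put $\sZ=\mathbb Z[t,t^{-1}]$ and $t_s=t^{L(s)}$. The Hecke algebra $\sH$ over $\sZ$ has quadratic relations $(T_s-t_s)(T_s+t_s^{-1})=0$. Write $C_w$ for the Kazhdan--Lusztig basis element called $c_w$ in \cite{Lu03}, so that $C_s=T_s+t_s^{-1}$. By \cite[6.6]{Lu03},
\begin{equation}\label{mult}
C_sC_w=(t_s+t_s^{-1})C_w\ \text{ if }sw<w,\qquad C_s\sH\subseteq\sum_{sz<z}\sZ C_z .
\end{equation}
A \emph{based module} is a quotient of two left ideals, each spanned by elements $C_w$. The left cell modules $S(\omega)$ are examples.

We refer to the properties P1--P15 of \cite[14.2]{Lu03}. They hold for equal parameters and in the quasi-split case (\cite[Chs.~15, 16]{Lu03}, \cite{EW14}), and for all weights in the dihedral types and in type $F_4$ \cite{Ge11}. This covers the Hecke algebras of all finite groups of Lie type. Only P9 matters in this section. It implies that distinct left cells in one two-sided cell are incomparable under $\leq_L$.

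For $J\subseteq S$, put $x_J=\sum_{w\in W_J}t^{L(w)}T_w$. From now on,
$$Y=\bigoplus_{J\subseteq S}\sH x_J .$$
By Frobenius reciprocity, $\Hom_\sH(\sH x_J,M)$ is
$$M^J=\{m\in M: T_sm=t_sm\text{ for all }s\in J\}.$$
We write $M^s$ when $J=\{s\}$. The next lemma is essentially \cite[Lem.~4.3]{DPS15}.

\begin{lem}\label{based}
If $M$ is based, then $M^J$ is spanned by the basis elements $C_w$ with $sw<w$ for all $s\in J$. Hence $N\to M\to M/N$ is a conflation for each submodule $N$ spanned by basis elements.
\end{lem}

\begin{proof}
These basis elements lie in $M^J$ by \eqref{mult}. Conversely, if $m\in M^s$, then $(t_s+t_s^{-1})m=C_sm$ involves only elements $C_z$ with $sz<z$.
\end{proof}

Let $\sC$ be the set of two-sided cells, ordered by $\leq\;=\;\leq_{LR}$. If $I\subseteq\sC$ is closed downwards, the $C_w$ with $w$ in a cell of $I$ span a two-sided ideal. Since $\sH_{\mathbb Q(t)}$ is semisimple, each of its simple modules therefore occurs in the cell modules of exactly one two-sided cell. This cell is its label. For $M$ based and $I$ closed downwards, $M_I$ is spanned by the basis elements belonging to cells in $I$.

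The section $(\sH x_J)_i/(\sH x_J)_{i-1}$ has as a basis the $C_w$ with $w\in c_i$ and $ws<w$ for all $s\in J$. Indeed, $\sH x_J$ consists of the $h$ with $hT_s=t_sh$ for $s\in J$, so the right-handed version of Lemma \ref{based} shows that it is based. Let $\Omega^+\supseteq\Omega$ index the left cell modules together with those of these sections which are not direct sums of left cell modules. If P9 holds, then $\Omega^+=\Omega$. In any case, Assumptions \ref{assume} hold with $\Lambda=\Omega^+$, and $\leq_{LR}$ is a preorder on $\Omega^+$ through the labels.

\begin{lem}\label{Yflag}
The module $Y$ is flagged.
\end{lem}

\begin{proof}
Let $M=\sH x_J$. Its sections lie in the classes $\sS_i$ by the definition of $\Omega^+$, and \eqref{flag} is a conflation by Lemma \ref{based}. The set $I=\{d:d\not\geq c_i\}$ is closed downwards and contains $c_1,\dots,c_{i-1}$. Also $\{d:d\not>c_i\}=I\sqcup\{c_i\}$. Comparing bases, we see that the submodule $M_I/M_{i-1}$ of $M/M_{i-1}$ maps isomorphically onto $M_{\not>c_i}/M_i$. This gives the required section.
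\end{proof}

Write $M^*=\Hom_\sZ(M,\sZ)$, a right $\sH$-module. Since $\sH$ is symmetric, $(\sH x_J)^*\cong x_J\sH$. Put
$$S_\lambda=S(\lambda)^*,\qquad X=\bigoplus_{\lambda\in\Omega^+}Y(\lambda)^*,\qquad T^+=(Y^+)^*=T\oplus X .$$

\begin{thm}\label{first}
Let $W$ be any finite Coxeter group, with any positive weight function. Then $X$ is filtered by dual left cell modules, and the modules
$$\Delta^+(\lambda)=\Hom_\sH(S_\lambda,T^+),\qquad\lambda\in\Omega^+,$$
form a stratifying system for $A^+=\End_\sH(T^+)$ relative to $\leq_{LR}^\op$. If P9 holds, the index set is $\Omega$. The same statements hold over $\mathbb Z[t^2,t^{-2}]$. In particular, \cite[Conj.~2.5.2]{DPS98} is true.
\end{thm}

\begin{proof}
Each $S(\lambda)$ is based, so each $Y(\lambda)$ is filtered by left cell modules. Duality identifies $\End_\sH(T^+)$ with $\End_\sH(Y^+)^\op$, and $\Hom_\sH(S_\lambda,T^+)$ with $\Hom_\sH(Y^+,S(\lambda))$. Now apply Lemma \ref{Yflag} and Theorem \ref{abstract}. Over $\mathbb Z[t^2,t^{-2}]$ the same argument applies with the bases $t^{L(w)}T_w$ and $t^{L(w)}C_w$, which span the same algebra by \cite[5.4]{Lu03}.
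\end{proof}

\section{Some results on category $\sO$}

\emph{In this section and the next, assume P1--P15.} These properties pass to parabolic subgroups, and $\Omega^+=\Omega$.

\subsection{Cells and characters}
Identify $\Irr W$ with the set of simple $\sH_{\mathbb C(t)}$-modules by specializing $t$ to $1$. For $E\in\Irr W$, let $c(E)$ be the two-sided cell whose cell modules contain $E$. Let $a_E$ be Lusztig's invariant, normalized by $a_\triv=0$ and $a_\sgn=L(w_0)$. For a reflection $r$ conjugate to $s\in S$, put $L_r=L(s)$. Let $m_E$ be the scalar by which $\sum_rL_r\,r$ acts on $E$. With $\mathbf a$ the $a$-function on cells, we have
\begin{equation}\label{aA}
\mathbf a(c(E))=a_{E\otimes\sgn},\qquad c(E\otimes\sgn)=c(E)w_0,\qquad m_E=a_{E\otimes\sgn}-a_E,
\end{equation}
and $c\mapsto cw_0$ reverses the order of $\sC$. See \cite[11.7, 20.6, 21.5]{Lu03} and, for the last formula, \cite{Ge11} or \cite[\S3.3]{CGG12}. By P4 and P11, $c<c'$ implies $\mathbf a(c)>\mathbf a(c')$. Hence
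\begin{equation}\label{monotone}
c(E)=c(F)\implies m_E=m_F,\qquad c(E)<c(F)\implies m_E>m_F .
\end{equation}

For $E'\in\Irr W_J$, let $\tilde c(E')$ be the two-sided cell of $W$ containing $c(E')$. Clearly $c(E')\leq c(F')$ implies $\tilde c(E')\leq\tilde c(F')$.

\begin{lem}\label{top}
(a) If $G$ occurs in $\Ind_{W_J}^WG'$, then $c(G)\leq\tilde c(G')$.

(b) If $m_F<0$, there are $J\subsetneq S$ and $F'\in\Irr W_J$ such that $F$ occurs in $\Ind_{W_J}^WF'$ and $c(F)=\tilde c(F')$.
\end{lem}

\begin{proof}
Some $C_w$ with $w\in c(G')$ acts nontrivially on $G'$, hence on $G$. So $G$ is a constituent of the ideal spanned by the $C_z$ with $z\leq_{LR}w$. This proves (a).

For (b), apply Proposition \ref{induced} to $F\otimes\sgn$. It gives $J\subsetneq S$ and a constituent $F'$ of the restriction of $F$ with $a_{F'\otimes\sgn}=a_{F\otimes\sgn}$. By \eqref{aA} and P12, the cells $c(F)\leq\tilde c(F')$ have the same $a$-value, so they are equal.
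\end{proof}

\subsection{The KZ functor}
Fix $\kappa_0\in\mathbb C$ with positive real part. Put $R=\mathbb C[[\hbar]]$ and $\kappa=\kappa_0+\hbar$, and make $R$ a $\sZ$-algebra by $t\mapsto\exp(\pi i\kappa)$. Let $V$ be the complex reflection representation. Let $\sO$ be the category $\sO$ of the rational Cherednik algebra over $R$ with Dunkl operators
$$\partial_y-\kappa\sum_rL_r\frac{\alpha_r(y)}{\alpha_r}(1-r),\qquad y\in V.$$
Let $\overline\sO$ be its reduction modulo $\hbar$. Denote the standard objects by $\Delta(E)$ and $\overline\Delta(E)$, the simple objects by $\sfL(E)$, and their projective covers in $\sO$ by $P(E)$. Let $\sO^\Delta$ be the category of objects with a standard filtration. We use the following known facts. For (O1) and (O2), see \cite{GGOR03} and \cite[\S5]{Ro08}. For (O3), see \cite{BE09,Sh11} and, over $R$, \cite[\S2.8]{Lo17} and \cite[\S6.1]{RSVV16}.

\begin{itemize}
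\item[(O1)] $\sO$ is a highest weight category over $R$, equivalent to the modules over a finite free $R$-algebra. The multiplicity of $\Delta(E)$ in $P(F)$ is $[\overline\Delta(E):\sfL(F)]$. If this is nonzero and $E\neq F$, or if $\Ext^1_\sO(\Delta(F),\Delta(E))\neq0$, then $m_E>m_F$.

\item[(O2)] There is a functor $\KZ:\sO\to\sH_R$-mod, represented by a projective object $P_{\KZ}$ with $\End(P_{\KZ})^\op=\sH_R$. It is fully faithful on projectives and becomes an equivalence when $\hbar$ is inverted. It kills a simple object exactly when its support is not all of $V$. The module $S(E):=\KZ\Delta(E)$ is an $R$-lattice in the simple module labeled $E$.

\item[(O3)] For $J\subseteq S$ there are exact biadjoint functors $\Ind_J$, $\Res_J$ between the categories $\sO$ of $W_J$ and $W$. The functor $\KZ$ takes them to induction and restriction for Hecke algebras. An object of $\overline\sO$ is killed by $\Res_J$ exactly when its support contains no point with stabilizer $W_J$.
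\end{itemize}

By (O1), $\Delta(\triv)$ is projective. So $Q_J:=\Ind_J\Delta(\triv)$ is projective, $\KZ Q_J\cong\sH_Rx_J$, and $Q_\emptyset\cong P_{\KZ}$. The following lemma is a variant of \cite[Prop.~5.9]{GGOR03} and \cite[Prop.~4.42]{Ro08}.

\begin{lem}\label{faithful}
Let $Q$ be a projective object with summand $Q_\emptyset$. Put $D=\End(Q)^\op$ and $\Phi=\Hom(Q,-):\sO\to D$-{\rm mod}. Let $k\in\{0,1\}$, and suppose that every simple object killed by $\Phi$ has support of codimension $>k$. Then $\Phi$ is fully faithful on $\sO^\Delta$. If $k=1$, the map $\Ext^1_\sO(M,N)\to\Ext^1_D(\Phi M,\Phi N)$ is onto for all $M,N\in\sO^\Delta$.
\end{lem}

\begin{proof}
Call an object negligible if $\Phi$ kills it. Such an object is $\hbar$-torsion by (O2), so it has finite length. Let $\sfL$ be simple and negligible, and let $N\in\sO^\Delta$. Since $\overline N=N/\hbar N$ is free over $\mathbb C[V]$, we have $\Hom(\sfL,\overline N)=0$. If $k=1$, any extension of $\sfL$ by $\overline N$ in $\overline\sO$ splits over $\mathbb C[V]$, by the codimension hypothesis. Its $\mathbb C[V]$-torsion submodule is stable under the Cherednik algebra, so the extension splits in $\overline\sO$. Now $\Hom(\sfL,N)=0$, and $\Ext^{i+1}_\sO(\sfL,N)\cong\Ext^i_{\overline\sO}(\sfL,\overline N)$ by Rees's lemma. Therefore
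\begin{equation}\label{negligible}
\Ext^i_\sO(Z,N)=0\quad\text{for $Z$ negligible and }i\leq k+1 .
\end{equation}

Let $\Psi=Q\otimes_D-$ be the left adjoint of $\Phi$, so that $\Phi\Psi\cong\mathrm{id}$. The counit $\Psi\Phi M\to M$ has negligible kernel and cokernel. By \eqref{negligible}, it induces an isomorphism on $\Ext^i_\sO(-,N)$ for $i\leq k$. The case $i=0$ gives full faithfulness.

Let $k=1$, and let $\Phi N\to X\to\Phi M$ be a short exact sequence. The kernel of $\Psi\Phi N\to\Psi X$ is negligible, so it is killed by the counit $\Psi\Phi N\to N$. Pushing out along this counit gives an extension of $\Psi\Phi M$ by $N$, which $\Phi$ takes to the given sequence. By the case $i=1$, it is pulled back from an extension of $M$ by $N$.
\end{proof}

Call a short exact sequence $N\to X\to M$ of modules over $\sH$ or $\sH_R$ \emph{exact in rank one} if $X^s\to M^s$ is onto for each $s\in S$. Conflations have this property, and it is preserved by flat base change.

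\begin{prop}\label{compare}
The functor $\KZ$ is fully faithful on $\sO^\Delta$. For $M,N\in\sO^\Delta$ it induces an isomorphism
$$\Ext^1_\sO(M,N)\cong\Ext^1_{Y_R}(\KZ M,\KZ N).$$
Every extension of $\KZ M$ by $\KZ N$ which is exact in rank one is a conflation.
\end{prop}

\begin{proof}
Full faithfulness is Lemma \ref{faithful} with $Q=Q_\emptyset$ and $k=0$. It implies that $\KZ$ is injective on $\Ext^1_\sO(M,N)$. It also gives $(\KZ M)^J=\Hom(Q_J,M)$, so $\KZ$ takes short exact sequences in $\sO^\Delta$ to conflations. It remains to show that an extension which is exact in rank one comes from $\sO$.

Take $Q=Q_\emptyset\oplus\bigoplus_sQ_{\{s\}}$, and let $\sfL$ be a simple object killed by $\Phi$. Then $\KZ$ kills $\sfL$, hence also $\Res_{\{s\}}\sfL$. In rank one $\overline\Delta(\sgn)$ is simple, by (O1), so every composition factor of $\Res_{\{s\}}\sfL$ is $\sfL(\triv)$. But
$$\Hom(P(\triv),\Res_{\{s\}}\sfL)=\Hom(Q_{\{s\}},\sfL)=0.$$
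So $\Res_{\{s\}}\sfL=0$ for all $s$. By (O3), the support of $\sfL$ has codimension at least $2$, and Lemma \ref{faithful} applies with $k=1$.

On $\sO^\Delta$ we have $\Phi=\Hom_{\sH_R}(\KZ Q,\KZ(-))$. A sequence which is exact in rank one stays exact under $\Hom_{\sH_R}(\KZ Q,-)$. The resulting extension of $\Phi M$ by $\Phi N$ comes from $\sO$. Multiplying by the idempotent of $D$ belonging to $Q_\emptyset$ recovers the original sequence, as an image under $\KZ$.
\end{proof}

For an $\sH_R$-lattice $M$, let $M^\vee$ be $\Hom_R(M,R)$, made a left module through the anti-automorphism $T_s\mapsto-T_s^{-1}$. Part (a) below is due to \cite[Thm.~6.8]{GGOR03} and, for unequal parameters, \cite[\S4]{CGG12}. We repeat the argument because it also gives (b).

\begin{lem}\label{cells}
(a) $S(\omega)_R$ is a direct sum of modules $S(E)$ with $\omega\subseteq c(E)$. Every $S(E)$ occurs for some $\omega$.

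(b) $S(E)^\vee\cong S(E\otimes\sgn)$.

(c) If $\Ext^1_\sO(\Delta(F),\Delta(E))\neq0$, then $\Ext^1_\sO(\Delta(E\otimes\sgn),\Delta(F\otimes\sgn))\neq0$.
\end{lem}

\begin{proof}
Let $\sH_{\geq j}$ be the intersection of $\sH_R$ with the sum of the generic isotypic components having $m_E\geq j$. Define $\sH_{>j}$ likewise. By (O1), a standard filtration of $P_{\KZ}$ can be arranged by the values of $m$, largest at the bottom, and each layer is a direct sum of standard objects. Its image under $\KZ$ has torsion-free sections, so it is the filtration by the $\sH_{\geq j}$. Thus
$$\sH_{\geq j}/\sH_{>j}\cong\bigoplus_{m_E=j}S(E)^{\dim E}.$$
By \eqref{monotone}, $\sH_{\geq j}$ is spanned by elements $C_w$. By \eqref{monotone} and P9, the displayed section is the direct sum of the corresponding modules $S(\omega)_R$. The Krull--Schmidt theorem gives (a).

We have $\sH_R^\vee\cong\sH_R$, and generically $\vee$ takes $E$ to $E\otimes\sgn$. So the annihilator of $\sH_{>j}$ in $\sH_R^\vee$ corresponds to $\sH_{\geq-j}$. Hence $(\sH_{\geq j}/\sH_{>j})^\vee\cong\sH_{\geq-j}/\sH_{>-j}$, and Krull--Schmidt gives (b).

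For a lattice $M$, the module $(M^\vee)^s$ consists of the linear forms vanishing on $C_sM$. Since $(t_s+t_s^{-1})M^s\subseteq C_sM\subseteq M^s$, it is $\Hom_R(M/M^s,R)$. If a sequence of lattices $N\to X\to M$ is exact in rank one, then $N/N^s\to X/X^s\to M/M^s$ is a short exact sequence of free $R$-modules. So $M^\vee\to X^\vee\to N^\vee$ is exact in rank one. Now (c) follows from (b) and Proposition \ref{compare}.
\end{proof}

\subsection{The highest weight order}

\begin{thm}\label{order}
Let $E,F\in\Irr W$.

(a) If $\Ext^1_\sO(\Delta(F),\Delta(E))\neq0$, then $c(E)<_{LR}c(F)$.

(b) If $E\neq F$ and $[\overline\Delta(E):\sfL(F)]\neq0$, then $c(E)<_{LR}c(F)$.
\end{thm}

\begin{proof}
In both parts $m_E>m_F$, so by \eqref{monotone} it suffices to prove $c(E)\leq c(F)$.

First, (a) implies (b). Indeed, (a) allows us to rearrange a standard filtration of $P(F)$ so that the sections $\Delta(G)$ with $c(G)\not\leq c(F)$ lie above all the others. The top section must be $\Delta(F)$, so there are no such sections.

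We prove (a) by induction on $|S|$, the case $S=\emptyset$ being empty. Since $m_E>m_F$, either $m_F<0$ or $m_E>0$.

Suppose that $m_F<0$. Choose $J$ and $F'$ as in Lemma \ref{top}(b), and put $P=\Ind_JP(F')$. This object is projective. By (O2) and (O3), its standard multiplicities are obtained from those of $P(F')$ by inducing characters. In particular, $\Delta(F)$ occurs in $P$. By (b) for $W_J$ and Lemma \ref{top}(a), each $\Delta(G)$ occurring in $P$ has $c(G)\leq\tilde c(F')=c(F)$, and hence $m_G\geq m_F$.

Choose a summand $P(G)$ of $P$ in which $\Delta(F)$ occurs. If $G\neq F$, then (O1) gives $m_F>m_G$, a contradiction. So $P(F)$ is a summand of $P$. The nonzero module $\Ext^1_\sO(\Delta(F),\Delta(E))$ is a quotient of $\Hom(N,\Delta(E))$, where $N$ is the kernel of $P(F)\to\Delta(F)$. Inverting $\hbar$ shows that $\Delta(E)$ occurs in $N$, hence in $P$. Therefore $c(E)\leq c(F)$.

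Suppose that $m_E>0$. Then $m_{E\otimes\sgn}<0$. Lemma \ref{cells}(c) and the case just treated give $c(F)w_0\leq c(E)w_0$, so again $c(E)\leq c(F)$.
\end{proof}

\section{$\Ext^1$-vanishing and further properties of $T^+$}

We return to $\sZ$. Let $\sJ$ be Lusztig's asymptotic ring, with scalars extended to $\sZ$. There is an algebra homomorphism $\varpi:\sH\to\sJ$ whose determinant, in the canonical bases, is a Laurent polynomial with leading coefficient $\pm1$. Each $S(\omega)$ is the restriction along $\varpi$ of $\sJ e_\omega$, for an idempotent $e_\omega$. See \cite[18.9, 18.10]{Lu03} and \cite[\S2.5]{GJ11}; here $\varpi$ is Lusztig's $\phi$ composed with his involution $\dagger$.

\begin{lem}\label{pure}
Put $\mathsf E=\Ext^1_\sH(S(\omega),S(\nu))$.

(a) $\mathsf E_{(p)}=0$ for every prime number $p$, where $(p)=p\sZ$.

(b) An element of $\mathsf E$ which vanishes at every height one prime of $\sZ$ is zero.
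\end{lem}

\begin{proof}
Over $\sZ_{(p)}$ the map $\varpi$ is an isomorphism, so $S(\omega)$ becomes projective. This proves (a).

Put $M=\sJ e_\omega$ and $N=\sJ e_\nu$. Since $\varpi$ is generically an isomorphism, $\Hom_\sH(M,N)=\Hom_\sJ(M,N)$. This is a $\sZ$-summand of $\Hom_\sZ(M,N)$: a retraction sends $g$ to the map $x\mapsto x\,g(e_\omega)$. It is also the kernel of the first differential
$$\delta:\Hom_\sZ(M,N)\longrightarrow\Hom_\sZ(\sH\otimes_\sZ M,N)$$
of the bar complex. So $\delta$ has projective image, and $\operatorname{coker}\delta$ has projective dimension at most $1$. By the Auslander--Buchsbaum formula, its associated primes have height at most $1$. As $\mathsf E\subseteq\operatorname{coker}\delta$, (b) follows.
\end{proof}

\begin{thm}\label{vanishing}
Let $\omega,\nu\in\Omega$ with $\nu\not<_{LR}\omega$. Then every short exact sequence $S(\nu)\to X\to S(\omega)$ which is exact in rank one splits. In particular,
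$$\Ext^1_Y(S(\omega),S(\nu))\neq0\implies\nu<_{LR}\omega .$$
\end{thm}

\begin{proof}
By Lemma \ref{pure}, it suffices to split the sequence over $\sZ_{(f)}$, for each irreducible $f\in\mathbb Z[t]$ of positive degree with $f(0)\neq0$. Choose $\kappa_0$ with positive real part so that $\exp(\pi i\kappa_0)$ is a root of $f$. Then $\sZ_{(f)}\to R$ is an injective local homomorphism of discrete valuation rings, hence faithfully flat. Over $R$ the sequence splits, by Lemma \ref{cells}(a), Proposition \ref{compare} and Theorem \ref{order}(a).
\end{proof}

\begin{cor}\label{ordinary}
Let $\theta$ be the least common multiple of the $1+t_s^2$, $s\in S$. If $\nu\not<_{LR}\omega$, then $\theta\cdot\Ext^1_\sH(S(\omega),S(\nu))=0$.
\end{cor}

\begin{proof}
Let $\xi$ be the class of $S(\nu)\to X\overset\pi\to S(\omega)$. Then $\theta\xi$ has middle term $X'=\{(x,m):\pi(x)=\theta m\}$. Given $m\in S(\omega)^s$, choose $x$ with $\pi(x)=m$. The pair $\bigl(\theta(t_s+t_s^{-1})^{-1}C_sx,\,m\bigr)$ lies in $(X')^s$. So $\theta\xi$ is exact in rank one, and Theorem \ref{vanishing} applies.
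\end{proof}

\begin{lem}\label{reorder}
If $M\in\sF$ and $I\subseteq\sC$ is closed downwards, then $M_I\to M\to M/M_I$ is a conflation with all terms in $\sF$.
\end{lem}

\begin{proof}
Use induction on the length of a filtration. Take a conflation $N\to M\to S(\omega)$ such that the lemma holds for $N$. Then $N_I\to M$ is an inflation, and the pushout
$$N/N_I\longrightarrow M/N_I\longrightarrow S(\omega)$$
is a conflation. If $c(\omega)\notin I$, then $M_I=N_I$, and we are done. If $c(\omega)\in I$, no label in $N/N_I$ is $<c(\omega)$, so the pushout splits by Theorem \ref{vanishing}. Thus $M/N_I\cong N/N_I\oplus S(\omega)$, and $M_I$ is the inverse image of the second summand. Pulling back gives a conflation $N_I\to M_I\to S(\omega)$. Finally, $M\to M/M_I\cong N/N_I$ is a composite of deflations.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Assume P1--P15, and let $T^+=(Y^+)^*=T\oplus X$ and $A^+=\End_\sH(T^+)$ be as in \S4. The modules $\Delta^+(\omega)$ form a stratifying system for $A^+$ relative to $(\Omega,\leq_{LR}^\op)$, and the following hold.

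(a) A module $M\in\sF$ lies in $\add Y^+$ if and only if $\Ext^1_Y(M,S(\omega))=0$ for all $\omega\in\Omega$. So $\add T^+$ and the Morita class of $A^+$ do not depend on any choices. They are also unchanged if Construction \ref{construct} is carried out with any partial order refining $\leq_{LR}$, such as one given by a height function.

(b) Let $J\subseteq S$, and let $T_J^+$ be the corresponding module for the parabolic subalgebra $\sH_J$. Induction takes $\add T_J^+$ into $\add T^+$, and restriction takes $\add T^+$ into $\add T_J^+$.

(c) Let $\zeta\in\mathbb C^\times$, and choose any $\kappa_0$ with positive real part and $\exp(\pi i\kappa_0)=\zeta$. There are equivalences
$$A^+_R\text{\rm-mod}\simeq\sO,\qquad (A^+\otimes_{\sZ,\,t\mapsto\zeta}\mathbb C)\text{\rm-mod}\simeq\overline\sO .$$
The first takes $\Delta^+(\omega)_R$ to $\bigoplus_E\Delta(E)^{[S(\omega):E]}$, and the second is its reduction modulo $\hbar$.
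\end{thm}

\begin{proof}
The first assertion is Theorem \ref{first}.

(a) Put $c=c(\omega)$. By Lemma \ref{reorder}, $Y(\lambda)_{\not>c}$ lies in $\sF$, and none of its labels is $>c$. So $\Ext^1_Y(Y(\lambda)_{\not>c},S(\omega))=0$ by Theorem \ref{vanishing}. Every class in $\Ext^1_Y(Y(\lambda),S(\omega))$ is therefore admissible, hence zero by Lemma \ref{young}(b). Thus $\Ext^1_Y(Y^+,-)$ vanishes on $\sF$.

For the converse, we claim that each $M\in\sF$ has a conflation $N\to Z\to M$ with $Z\in\add Y^+$ and $N\in\sF$. Let $M'\to M\to S(\omega)$ be a conflation, and suppose that $N'\to Z'\to M'$ has been found. Lift $Y(\omega)\to S(\omega)$ to $M$, and let $N$ be the kernel of $Z'\oplus Y(\omega)\to M$. Apply $\Hom_\sH(Y,-)$ and the snake lemma. This shows that the last map is a deflation, and that $N'\to N\to\ker(Y(\omega)\to S(\omega))$ is a conflation. Its third term lies in $\sF$ by Lemma \ref{lift}, which proves the claim. If $M$ satisfies the stated vanishing, then $N\to Z\to M$ splits.

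Now replace $\leq_{LR}$ by a refinement. Sets closed downwards for the new order are closed downwards for $\leq_{LR}$, and the set $\{d:d\not>c\}$ can only shrink. So the proof of Lemma \ref{Yflag} and the argument above still apply, and they give the same description of $\add Y^+$.

(b) We work with left modules, and dualize at the end. The functors $\Ind$ and $\Res$ between $\sH_J$-mod and $\sH$-mod are exact and biadjoint. We have $\Ind Y_J\in\add Y$, and $\Res Y\in\add Y_J$ by the Mackey formula. So both functors preserve conflations, and
$$\Ext^1_Y(\Ind M,N)\cong\Ext^1_{Y_J}(M,\Res N),\qquad\Ext^1_{Y_J}(\Res N,M)\cong\Ext^1_Y(N,\Ind M).$$
A module induced from a left cell module is based \cite{Ge03}. The restriction of a left cell module is filtered by submodules spanned by basis elements, with left cell modules as sections \cite[9.11]{Lu03}. By Lemma \ref{based} and its proof, both functors therefore preserve the classes $\sF$. Now apply (a) to $\Ind Y_J^+$ and to $\Res Y^+$.

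(c) By Lemma \ref{cells}(a), Proposition \ref{compare} and induction along a filtration, $M_R$ lies in $\KZ(\sO^\Delta)$ for each $M\in\sF$, and conflations in $\sF$ give short exact sequences in $\sO^\Delta$. Write $Y^+_R\cong\KZ P$. By (a), flat base change and Proposition \ref{compare}, $\Ext^1_\sO(P,\Delta(E))=0$ for all $E$. In a highest weight category, $P$ is a quotient of a projective object with kernel in $\sO^\Delta$. Hence $P$ is projective. The deflations $Y(\omega)\to S(\omega)$ show that $P$ maps onto every $\Delta(E)$, so it is a generator. By full faithfulness, $\End(P)^\op=A^+_R$ and $\Hom(P,\Delta(E))=\Hom_{\sH_R}(Y^+_R,S(E))$. Thus $\Hom(P,-)$ is an $R$-linear equivalence with the stated effect on standard objects. Restricting it to the objects killed by $\hbar$ gives the second equivalence.
\end{proof}

\begin{rems}
(a) The factor $\theta$ in Corollary \ref{ordinary} cannot be dropped. In type $A_1$, the group $\Ext^1_\sH$ between the two cell modules is $\sZ/(1+t_s^2)$ in both directions.

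(b) By Theorem \ref{order} and \eqref{aA}, if $\sfL(F)$ is a composition factor of $\overline\Delta(E)$ and $E\neq F$, then $a_E<a_F$. Statements of this kind for the groups $G(\ell,1,n)$ are in \cite[\S5]{CGG12}.

(c) We do not prove P9, or P1--P15, in any new case. For those weights in type $B_n$ where they remain open, Theorem \ref{first} holds with the index set $\Omega^+$, while \S\S5, 6 are conditional.
\end{rems}

\appendix
\section{Truncated induction}

Call $E\in\Irr W$ \emph{induced} if there are $J\subsetneq S$ and a constituent $E'$ of its restriction to $W_J$ with $a_{E'}=a_E$. It is known from Lusztig's work that, for $W\neq1$, at least one of $E$ and $E\otimes\sgn$ is induced; see \cite{Lu84,Ge11}. We need to know that the sign of $m_E$ picks out one that is. The properties P1--P15 are not used here.

\begin{prop}\label{induced}
If $m_E>0$, then $E$ is induced.
\end{prop}

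\begin{proof}
Both $a$ and $m$ are additive over direct products, so we may take $W$ irreducible. When $L$ is constant on $S$, we may rescale it to be $1$.

\smallskip\noindent
\emph{Types $A_n$ and $I_2(k)$.} In type $A_n$ we have $E\neq\sgn$. The restriction of $E$ to the column stabilizer of its partition contains the sign character, with the same $a$-value. In the dihedral case, $m_E=0$ in dimension $2$. So $E$ is trivial, or it is the linear character with $s\mapsto-1$ and $s'\mapsto1$, where $L(s)<L(s')$. The latter has $a_E=L(s)$, and we take $J=\{s\}$.

\smallskip\noindent
\emph{Types $B_n$ and $D_n$.} In type $B_n$, let the transpositions have weight $\alpha>0$ and the sign changes weight $r\alpha$, where we allow $r\geq0$. Let $E$ correspond to the bipartition $(\lambda,\mu)$, with $((n),\emptyset)$ trivial. Arrange the numbers
$$\lambda_i-i+\tfrac{1+r}2,\qquad\mu_i-i+\tfrac{1-r}2\qquad(i\geq1)$$
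in one sequence $z_1\geq z_2\geq\cdots$. Let $z_i^0$ be the sequence for $(\emptyset,\emptyset)$. Then $z_i=z_i^0$ for large $i$, and
\begin{equation}\label{symbols}
a_E=\alpha\sum_i(i-1)(z_i-z_i^0),\qquad m_E=\alpha\sum_i\bigl(z_i^2-(z_i^0)^2\bigr).
\end{equation}
The first formula is \cite[22.14]{Lu03}. The second is the usual content formula: a box of content $c$ contributes $\alpha(2c+r)$ if it lies in $\lambda$, and $\alpha(2c-r)$ if it lies in $\mu$.

Suppose that $z_k-z_{k+1}>1$ for some $k$. Subtracting $1$ from $z_1,\dots,z_k$ removes vertical strips of total size $k$ from $\lambda$ and $\mu$, and gives a character $E''$ of $B_{n-k}$. By Pieri's rule, $E''\boxtimes\sgn$ occurs in the restriction of $E$ to $B_{n-k}\times\mathfrak S_k$. By \eqref{symbols}, $a_E=a_{E''}+\alpha\binom k2$. So $E$ is induced.

Suppose that there is no such $k$. We show that $m_E\leq0$. Let $\rho(u)$ be the number of $i$ with $|u-z_i|<\frac12$, and put $\tau=z_1+\frac12\geq0$. Almost everywhere, $\rho\leq2$, with $\rho\geq1$ on $(-\infty,\tau)$ and $\rho=0$ on $(\tau,\infty)$. For $x\geq0$, let $\sigma_x$ take the values $2,1,0$ on $(-\infty,-x)$, $(-x,x)$, $(x,\infty)$, respectively. The function $\rho$ for $(\emptyset,\emptyset)$ is $\sigma_{r/2}$, and $\sigma_\tau-\sigma_{r/2}$ is odd with compact support. Hence $\int(\rho-\sigma_\tau)\,du=0$ and $\int u^2(\rho-\sigma_\tau)\,du=m_E/\alpha$. It follows that
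$$m_E/\alpha=\int(u^2-\tau^2)(\rho-\sigma_\tau)\,du\leq0,$$
since the integrand is nonpositive on each of the three intervals.

For $D_n$, take $r=0$. The constituents of the restriction of $E$ to $D_n$ have the same $a$ and $m$ as $E$, and $B_{n-k}\times\mathfrak S_k$ meets $D_n$ in a proper parabolic subgroup. So, if $m_E>0$, one constituent is induced. If there are two, the graph automorphism interchanges them.

\smallskip\noindent
\emph{Type $F_4$.} Let $s_1,s_2$ have weight $\alpha$ and $s_3,s_4$ weight $\beta\geq\alpha$. The table lists all $E$ with $m_E>0$; the three rows in which $m_E$ is a multiple of $\beta-\alpha$ are omitted when $\alpha=\beta$. For the values $a_E$, see \cite[\S1.3]{GJ11}, and for the restrictions, see \cite{Al05}. The bipartitions denote characters of $B_3=\langle s_1,s_2,s_3\rangle$, whose $a$-values are given by \eqref{symbols}.
$$\begin{array}{c|c|c|l}
\dim E&m_E&a_E=a_{E'}&E'\\\hline
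1&12(\alpha+\beta)&0&\triv\text{ of }\{1\}\\
2&12\beta&\alpha&\sgn\text{ of }\langle s_1\rangle\\
4&6(\alpha+\beta)&\beta&\sgn\text{ of }\langle s_3\rangle\\
4&6(\beta-\alpha)&3\alpha+\beta&\sgn\text{ of }\langle s_1,s_2,s_4\rangle\\
8&6\alpha&3\beta&\sgn\text{ of }\langle s_3,s_4\rangle\\
9&4(\beta-\alpha)&2\alpha+2\beta&\sgn\text{ of }\langle s_2,s_3\rangle\\
1&12(\beta-\alpha)&\max(3\alpha,5\alpha-\beta)&((1^3),\emptyset)\\
2&12\alpha&\max(2\beta-\alpha,3\beta-3\alpha)&(\emptyset,(3))\\
9&4(\alpha+\beta)&\max(\alpha+\beta,2\beta-\alpha)&((1),(2))\\
8&6\beta&\max(3\alpha,\alpha+\beta)&((1^2),(1))
\end{array}$$

\smallskip\noindent
\emph{Types $H_3$ and $H_4$.} Write $d_b$ for the character of degree $d$ which first occurs in the $b$th symmetric power of $V$. The following are the characters with $m_E>0$ in the tables of \cite{GP00}. Each group of characters is followed by a parabolic subgroup whose sign character serves as $E'$.
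\begin{itemize}
\item[$H_3$:] $1_0$ $(\emptyset)$; $3_1,3_3$ $(A_1)$; $5_2$ $(2A_1)$.
\item[$H_4$:] $1_0$ $(\emptyset)$; $4_1,4_7$ $(A_1)$; $9_2,9_6$ $(2A_1)$; $16_3,16_6$ $(A_2)$; $25_4$ $(A_2+A_1)$; $36_5$ $(I_2(5))$.
\end{itemize}

\smallskip\noindent
\emph{Types $E_6,E_7,E_8$.} The invariants $a$ and $m$ are constant on families, and we reduce to special characters. Let $1/f_G>0$ be the lowest coefficient of the generic degree of $G$. Suppose that $E$ and $E'\in\Irr W_J$ are special, with $J\neq S$, and that
\begin{equation}\label{smooth}
E\text{ occurs in }\Ind E',\qquad a_E=a_{E'},\qquad f_E=f_{E'}.
\end{equation}
We claim that every $F$ in the family of $E$ is induced. Comparing lowest terms of generic degrees gives $1/f_{E'}=\sum_{a_G=a_{E'}}[\Ind E':G]/f_G$. So $E$ is the only member of its family in $\Ind E'$, and it occurs once. Let $\{G,F\}$ be the multiplicity of the principal series unipotent character labeled $G$ in the almost character labeled $F$, for a split finite group of this type. By \cite[4.23]{Lu84}, it vanishes unless $G$ and $F$ lie in one family, and it is nonzero if $G$ is the special member of the family of $F$. Both labelings are compatible with Harish-Chandra induction and restriction, so
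$$\{E',\Res F\}=\{\Ind E',F\}=\{E,F\}\neq0 .$$
Thus $\Res F$ has a constituent in the family of $E'$, which proves the claim.

There are $8$, $17$ and $22$ special characters with $m_E>0$ in the three types. We list each of them with an $E'$ satisfying \eqref{smooth}. For the families and the invariants $a$ and $f$, see \cite[4.11--4.13]{Lu84}, and for the multiplicities, see \cite{Al05}. A Dynkin type alone stands for its sign character. A type followed by $[a]$ stands for its special character with $f>1$ and that $a$-value.
\begin{itemize}
\item[$E_6$:] $1_0$ $(\emptyset)$; $6_1$ $(A_1)$; $20_2$ $(2A_1)$; $30_3$ $(D_4[3])$; $64_4$ $(A_2+A_1)$; $60_5$ $(A_2+2A_1)$; $81_6$ $(A_3)$; $24_6$ $(2A_2)$.

\item[$E_7$:] $1_0$ $(\emptyset)$; $7_1$ $(A_1)$; $27_2$ $(2A_1)$; $21_3$ $((3A_1)'')$; $56_3$ $(D_4[3])$; $120_4$ $(D_4[3]+A_1)$; $189_5$ $(A_2+2A_1)$; $210_6$ $(A_3)$; $168_6$ $(2A_2)$; $105_6$ $(A_2+3A_1)$; $189_7$ $((A_3+A_1)'')$; $315_7$ $(E_6[7])$; $405_8$ $(D_5[7]+A_1)$; $378_9$ $(A_3+A_2)$; $210_{10}$ $(A_3+A_2+A_1)$; $420_{10}$ $(D_6[10])$; $105_{12}$ $(D_4)$.

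\item[$E_8$:] $1_0$ $(\emptyset)$; $8_1$ $(A_1)$; $35_2$ $(2A_1)$; $112_3$ $(D_4[3])$; $210_4$ $(D_4[3]+A_1)$; $560_5$ $(A_2+2A_1)$; $567_6$ $(A_3)$; $700_6$ $(D_4[3]+A_2)$; $1400_7$ $(E_6[7])$; $1400_8$ $(E_6[7]+A_1)$; $3240_9$ $(A_3+A_2)$; $2268_{10}$ $(D_6[10])$; $2240_{10}$ $(D_5[7]+A_2)$; $4096_{11}$ $(E_7[11])$; $525_{12}$ $(D_4)$; $4200_{12}$ $(D_7[12])$; $4536_{13}$ $(A_4+A_2)$; $2800_{13}$ $(E_7[13])$; $2835_{14}$ $(A_4+A_2+A_1)$; $6075_{14}$ ($378_{14}$ of $E_7$); $4200_{15}$ $(D_4+A_2)$; $5600_{15}$ $(E_7[15])$.
\end{itemize}
This completes the proof.
\end{proof}

\end{document}
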